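\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral clusters on a convex domain]{On the $L^p$ norms of spectral clusters on a convex domain and for Lipschitz metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $L^p$ norms of spectral clusters of the Dirichlet Laplacian on an arbitrary bounded convex domain in $\R^d$, $d\ge2$. Sogge's estimate is shown to hold for all $p>2(d+2)/(d-1)$, with a constant that does not involve the curvature of the boundary. This threshold cannot be lowered, and we obtain the optimal exponent for every $p$.

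The proof allows Lipschitz coefficients. It therefore also determines the optimal exponents for Lipschitz metrics on closed manifolds, which Koch, Smith and Tataru had found for $d=2$ and, for part of the range of $p$, in higher dimensions. At and below the threshold our bounds lose an arbitrarily small power of the frequency.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded convex domain, and let $g$ be a real symmetric matrix function on $\Omega$ that is Lipschitz and uniformly positive definite. We write $L$ for $-\dv(g\nabla)$ with Dirichlet boundary conditions, so that $g=I$ gives the Dirichlet Laplacian. For $\lambda\ge1$ let $\Pi_\lambda$ be the spectral projection of $\sqrt L$ onto $[\lambda,\lambda+1]$. Functions in its range are called spectral clusters. Our subject is the growth of the norm $\|\Pi_\lambda\|_{2\to p}$ from $L^2$ to $L^p$.

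On a smooth closed manifold Sogge~\cite{So} proved the sharp bound
\begin{equation}\label{sogge}
\|\Pi_\lambda\|_{2\to p}\le C\lambda^{\frac{d-1}2-\frac dp}
\end{equation}
for $p\ge 2(d+1)/(d-1)$, and Smith~\cite{Sm1} extended it to $C^{1,1}$ metrics. A boundary, or a metric that is only Lipschitz, can trap waves and shorten this range. Grieser~\cite{Gr} observed this for the disk. Smith and Sogge~\cite{SS1} constructed Lipschitz metrics for which clusters concentrate in a tube of radius $\lambda^{-2/3}$. For these the exponent is at least
\[
\gamma(p)=\begin{cases}\frac{2(d-1)}3\bigl(\frac12-\frac1p\bigr),&2\le p\le p_d,\\[3pt] \frac{d-1}2-\frac dp,&p_d\le p\le\infty,\end{cases}
\qquad\text{where } p_d=\frac{2(d+2)}{d-1}.
\]
Whether anything worse can happen has, to our knowledge, remained open for $d\ge3$; see~\cite{Sm2,KST}. We show that $\gamma(p)$ is the right exponent, both for convex domains and for Lipschitz metrics.

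\begin{theorem}\label{main}
Let $\Omega$ and $g$ be as above and let $\eps>0$. For all $\lambda\ge1$,
\begin{equation}\label{bounds}
\|\Pi_\lambda\|_{2\to p}\le C\lambda^{\gamma(p)}\quad\text{if } p_d<p\le\infty,\qquad
\|\Pi_\lambda\|_{2\to p}\le C_\eps\lambda^{\gamma(p)+\eps}\quad\text{if } 2\le p\le p_d.
\end{equation}
Apart from $d$, $p$ and $\eps$, the constants depend only on the inradius and diameter of $\Omega$ and on the ellipticity and Lipschitz bounds for $g$. In each dimension there is a convex domain on which, with $g=I$, the exponent $\gamma(p)$ cannot be lowered for any $p$.
\end{theorem}

\begin{theorem}\label{closed}
Let $M$ be a closed manifold of dimension $d\ge2$ with a Lipschitz Riemannian metric and a positive Lipschitz density $\mu$. Then \eqref{bounds} holds for the operator associated with the form $\int_M|\nabla u|^2\,d\mu$ in $L^2(M,\mu)$.
\end{theorem}

\begin{corollary}\label{bdry}
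On a smooth compact Riemannian manifold with boundary, \eqref{sogge} holds for the Dirichlet and Neumann Laplacians whenever $p>p_d$.
\end{corollary}

\begin{proof}
As in~\cite{SS2}, double the manifold in boundary normal coordinates. The doubled metric is Lipschitz, and clusters extend to clusters by odd or even reflection. Now apply Theorem~\ref{closed}.
\end{proof}

For Lipschitz metrics Smith~\cite{Sm2} obtained the exponent $\gamma(p)$, with no loss, for $p\le2(d+1)/(d-1)$ and for $p=\infty$. The closest earlier work is that of Koch, Smith and Tataru~\cite{KST}. For $d=2$ they obtained $\gamma(p)$ for all $p$, with a logarithmic loss when $6<p\le8$. For $d\ge3$ they proved \eqref{sogge} for $p>(6d-2)/(d-1)$. Theorem~\ref{closed} is thus an advance for $d\ge3$, where it replaces $6d-2$ by the optimal value $2d+4$.

For smooth boundaries Smith and Sogge~\cite{SS2} proved \eqref{sogge} for $p\ge8$ if $d=2$, for $p\ge5$ if $d=3$, and for $p\ge4$ if $d\ge4$. Corollary~\ref{bdry} enlarges this range in every dimension $d\ge5$, although for smooth boundaries $p_d$ is not expected to be optimal when $d\ge3$. Planar polygons are treated in~\cite{BFM}. We know of no earlier sharp bounds for general convex domains. We do not decide whether the $\eps$ in \eqref{bounds} can be removed.

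Our treatment of the boundary resembles that of Larson~\cite{La}, who refined the improved Berezin inequalities of~\cite{GLW}. One locates the effect of the boundary in the layers $\Omega\setminus\Omega_s$, where $\Omega_s$ is the inner parallel set at distance $s$, and controls these layers by convexity and the inradius instead of by curvature. In~\cite{La} this is done for a trace. Here we need it for a single cluster $u$, in the form
\begin{equation}\label{layer0}
\int_{\Omega\setminus\Omega_s}|u|^2\le C\lambda^2s^3\|u\|_2^2,\qquad s\ge1/\lambda .
\end{equation}
When directions of propagation are resolved to an angle $\theta$, this allows us to discard the layer of width $1/(\lambda\theta)$.

Section~\ref{s2} contains the layer estimate. In Section~\ref{s3} we prove an $L^p$ bound for a first order equation. It uses the broad--narrow method of Bourgain and Guth~\cite{BG}, with decoupling~\cite{BD} for the narrow part as in~\cite{Gu2}. For the broad part we track the flow of energy between directions, which is also central to~\cite{KST}. We do this through mass currents, in the spirit of~\cite{PV}, and a Kakeya inequality for their flow lines. The theorems are deduced in Section~\ref{s4}.

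\section{A boundary layer estimate for convex domains}\label{s2}

We rescale so that the frequency is $1$ and the domain has size $R=\lambda$. Thus, for a fixed $A\ge 1$ and large $R$, let $\Omega$ be convex and assume that
\begin{equation}\label{set1}
B(0,R/A)\subset\Omega\subset B(0,AR),\qquad A^{-1}\le g\le A,\qquad|\nabla g|\le A/R .
\end{equation}
Put $P=-\dv(g\nabla)-1$ and let $u\in H^1_0(\Omega)$, extended by zero, satisfy
\begin{equation}\label{set2}
\|u\|_2^2\le R,\qquad \|Pu\|_{L^2(\Omega)}^2\le1/R .
\end{equation}
Then $\|\nabla u\|_2^2\lesssim R$, and $u\in H^2(\Omega)$ by \cite[Theorem~3.2.1.2]{Gri}. Constants implicit in $\lesssim$ depend only on $d$, $p$ and $A$, unless a subscript indicates otherwise.

Let $\delta(x)=\inf_{|\nu|=1}\sup_{y\in\Omega}\,(y-x)\cdot\nu$. This function is concave and $1$-Lipschitz on $\R^d$. In $\Omega$ it is the distance to the boundary, so that $\Omega_s=\{\delta\ge s\}$.

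\begin{lemma}\label{layer}
There is $N_0=N_0(d,A)$ with the following property. For $1\le w\le R^{1/3}$ put
\[
m=\frac wR+\frac1{w^2}\Bigl(1+\frac{\delta_+}w\Bigr)^{-N_0}.
\]
Then $u=v+z$, where $v\in H^2(\R^d)$ is supported in $\Omega_w$ and
\[
\|z\|_2^2\lesssim w^3,\qquad \|\nabla v\|_2^2\lesssim R,\qquad \int m|v|^2+m^{-1}|Pv|^2\lesssim w .
\]
\end{lemma}

After rescaling, the bound on $z$ gives \eqref{layer0}, which is trivial for $s\ge\lambda^{-2/3}$.

\begin{proof}
We may take $u$ real. Multiply $Pu$ by $x\cdot\nabla u$ and integrate by parts. Since $\nabla u$ is parallel to the outer normal $\nu$ on $\partial\Omega$, we obtain Rellich's bound $\int_{\partial\Omega}(x\cdot\nu)\,g\nabla u\cdot\nabla u\lesssim R$. Convexity gives $x\cdot\nu\ge r:=R/A$. Hence
\begin{equation}\label{rellich}
\int_{\partial\Omega}|\nabla u|^2\lesssim1 .
\end{equation}

We regularize $w+\delta$ as in~\cite{Li}. Let $\omega$ be a smooth even probability density supported in $B(0,1/2)$, and define $\varrho(x)$ for $x\in\overline\Omega$ by
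\[
\varrho=w+\int\delta(x+\varrho y)\,\omega(y)\,dy .
\]
The right side is $\frac12$-Lipschitz in $\varrho$, so the solution is unique. Jensen's inequality and implicit differentiation give
\[
\tfrac23(w+\delta)\le\varrho\le w+\delta,\qquad|\nabla^k\varrho|\lesssim_k\varrho^{1-k}.
\]
The hypograph of $\varrho$ is a superlevel set of a concave function of $(x,\varrho)$, so $\varrho$ is concave. If $\delta(x)\le r/3$ and $R$ is so large that $w\le r/6$, then $-x\cdot\nabla\varrho(x)\ge\varrho(0)-\varrho(x)\ge r/6$. Thus
\begin{equation}\label{grad}
|\nabla\varrho|\gtrsim1\quad\text{on }\Omega\setminus\Omega_{r/3}.
\end{equation}

We now prove a Carleman estimate with the convex weight $\phi=-\tau\log\varrho$, where $\tau\ge1$. Put $f=e^\phi u$, $X=g\nabla\phi$, $q=X\cdot\nabla\phi$ and $h=g^{ij}\partial_i\partial_j\phi$. Then
\[
-e^\phi Pu=f_1+f_2+O(|\nabla\phi|/R)f,\qquad f_1=\dv(g\nabla f)+(1+q)f,\quad f_2=-2X\cdot\nabla f-hf .
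\]
Write $\equiv$ for equality up to $O_\tau(w^{-2\tau-1})$. Since $\varrho\ge\frac23w$, we have $\|f_1+f_2\|_2^2\equiv0$ by \eqref{set2}. In the following integrations by parts the boundary terms are $\equiv0$ by \eqref{rellich}. So is every term in which a derivative falls on $g$, being at most $C_\tau R^{-1}w^{-2\tau-1}\|u\|_{H^1}^2$. We find
\begin{align*}
-2\int\dv(g\nabla f)\,X\cdot\nabla f&\equiv2\int\nabla^2\phi(g\nabla f,g\nabla f)-\int h\,g\nabla f\cdot\nabla f,\\
-\int\dv(g\nabla f)\,hf&\equiv\int h\,g\nabla f\cdot\nabla f-\frac12\int g^{ij}g^{kl}\,\partial_i\partial_j\partial_k\partial_l\phi\;f^2,\\
\int(1+q)ff_2&\equiv2\int\nabla^2\phi(X,X)f^2 .
\end{align*}
The left sides add up to $\int f_1f_2\le\frac14\|f_1+f_2\|_2^2$. Concavity of $\varrho$ gives $\nabla^2\phi\ge\tau\varrho^{-2}\nabla\varrho\otimes\nabla\varrho$. By \eqref{grad}, $\nabla^2\phi(X,X)\gtrsim\tau^3\varrho^{-4}$ outside $\Omega_{r/3}$, whereas $|\nabla^4\phi|\lesssim\tau\varrho^{-4}$. Moreover $\int_{\Omega_{r/3}}\varrho^{-4}f^2\equiv0$. Fixing $\tau=\tau(d,A)$ large, we conclude that
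\[
\int_\Omega\varrho^{-4}f^2+\varrho^{-2}(g\nabla\varrho\cdot\nabla f)^2\lesssim w^{-2\tau-1}.
\]
With $N_0=2\tau+4$ this implies
\begin{equation}\label{carl}
\int_\Omega\Bigl(1+\frac\delta w\Bigr)^{-N_0}\Bigl(w^{-2}u^2+(g\nabla\varrho\cdot\nabla u)^2\Bigr)\lesssim w .
\end{equation}

Let $\chi$ be a smooth function of $\varrho/w$ that equals $1$ for $\varrho\le2w$ and $0$ for $\varrho\ge3w$. Put $z=\chi u$ and $v=u-z$. Then
\[
Pv=(1-\chi)Pu+2g\nabla\chi\cdot\nabla u+u\dv(g\nabla\chi).
\]
The last two terms are supported where $m\gtrsim w^{-2}$, and are $O(w^{-1}|g\nabla\varrho\cdot\nabla u|+w^{-2}|u|)$. All the claims follow from \eqref{set2}, \eqref{carl} and $m\ge w/R$.
\end{proof}

\section{Bounds for a first order equation}\label{s3}

Write points of $\R^d$ as $(t,x)\in\R\times\R^n$ with $n=d-1$. Put $D=-i\nabla_x$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. In this section convolutions and Fourier supports refer to $x$, unless stated otherwise. Let $\kappa(t,x,\xi)$ be real, vanish for $|\xi|\ge1$, and satisfy
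\begin{equation}\label{kappa}
|\partial_\xi^\alpha\kappa|+R\,|\nabla_{t,x}\partial_\xi^\alpha\kappa|\lesssim_\alpha1,\qquad-\nabla_\xi^2\kappa\gtrsim I\quad\text{for }|\xi|\le\tfrac14 .
\end{equation}
Put $G=-i\partial_t-\kappa(t,x,D)$.

\begin{proposition}\label{evol}
Let $p_d<p<\infty$ and $\sup_t\|u(t)\|_2\lesssim1$. Suppose that for every $1\le w\le R^{1/3}$ we can write $u=v+z$, where $v$ and $z$ vanish for $|t|\ge2AR$ and have Fourier support in $|\xi|\le\frac18$, in such a way that
\begin{equation}\label{hyp}
\iint|z|^2\lesssim w^3,\qquad\int\cE(t)\,dt\lesssim w,\qquad \cE(t):=\int m|v|^2+m^{-1}|Gv|^2\,dx .
\end{equation}
Here $m$ is a weight with $w/R\le m\le2w^{-2}$ and $m(t,x)\lesssim\langle(x-y)/w\rangle^{N_0}m(t,y)$. Then $\|u\|_{L^p(\R^d)}\lesssim1$.
\end{proposition}

By Schur's test, $\kappa(t,x,D)$ differs from its adjoint by $O(1/R)$. Hence
\begin{equation}\label{energy}
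\Bigl|\frac d{dt}\|v(t)\|_2^2\Bigr|\lesssim\cE(t).
\end{equation}

We shall use two published results. The first is due to Mendel and Naor~\cite{MN}; see also~\cite{BLMN}.

\begin{theorem}\label{ramsey}
For each $\theta<1$ there is $M$ such that every finite metric space $E$ has a subset of at least $|E|^\theta$ points that embeds in an ultrametric space with distortion at most $M$.
\end{theorem}

The second is the decoupling theorem of Bourgain and Demeter~\cite{BD}.

\begin{theorem}\label{dec}
Let $k\ge1$ and $2\le p\le2(k+2)/k$. Let $\eta_b$ be $K^{-1}$-separated points in a fixed ball of $\R^k$, and let $F_b\in L^p(\R^{k+1})$ have Fourier support in $\{|\eta-\eta_b|\le C/K,\ |\tau-|\eta|^2|\le C/K^2\}$. Then $\|\sum F_b\|_p\le C_\eps K^\eps(\sum\|F_b\|_p^2)^{1/2}$ for each $\eps>0$.
\end{theorem}

Our first lemma is a multilinear Kakeya inequality for Lipschitz curves. Guth~\cite{Gu1} proved the endpoint case with a small power loss in the size of the region, and reports related unpublished work of Cs\"ornyei and Jones. We need a version with no loss, away from the endpoint.

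\begin{lemma}\label{kakeya}
Let $2\le\ell\le d$ and $q>1/(\ell-1)$. There is $\eps_0>0$ with the following property. For $1\le i\le\ell$ let $\mu_i$ be a finite measure on a family of curves in $\R^d$, such that any two points $X,Y$ of one curve satisfy $|X_j-Y_j|\le\eps_0|X_i-Y_i|$ for all $j\ne i$. Let $\mu_i(Z)$ be the measure of the curves meeting $B(Z,\Lambda)$. Then
\[
\sum_{Z\in\Z^d}\prod_{i=1}^\ell\mu_i(Z)^q\le C(d,q,\Lambda)\prod_{i=1}^\ell\|\mu_i\|^q .
\]
\end{lemma}

\begin{proof}
Normalize $\|\mu_i\|=1$ and put $F(Z)=\prod_i\mu_i(Z)^{1/(\ell-1)}\le1$. Choose $\theta<1$ with $q(\ell-1)\theta^d>1$, let $M$ be as in Theorem~\ref{ramsey}, and put $\eps_0=1/(5M)$. It suffices to show that $\alpha|E|^{\theta^d}\le C$ for every finite $E\subset\Z^d$ on which $F\ge\alpha$.

Apply Theorem~\ref{ramsey} successively for $j=1,\dots,d$, giving distinct points the distance $\max\{|Z_j-Z_j'|,1/(2M)\}$. We obtain $E_0\subset E$ with $|E_0|\ge|E|^{\theta^d}$. Suppose that the $j$th coordinates of a set $S\subset E_0$ span an interval of length $\Delta>0$. By the ultrametric inequality, two consecutive values among them differ by at least $\Delta/M$.

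Let $\mu_i(S)$ be the measure of the curves meeting $\bigcup_{Z\in S}B(Z,\Lambda)$. We claim that
\[
\alpha|S|\le C_0\prod_i\mu_i(S)^{1/(\ell-1)}\qquad\text{for all } S\subset E_0,
\]
where $C_0=(4M\Lambda+1)^d$, and we argue by induction on $|S|$. Let $\Delta$ be the largest span of a coordinate on $S$, attained by the $j$th one. If $\Delta\le4M\Lambda$, then $|S|\le C_0$ and the claim is clear. Otherwise split $S=S_1\cup S_2$ at a gap of length at least $\Delta/M$ in the $j$th coordinate.

A curve meeting balls from both parts has points with $|X_j-Y_j|\ge\Delta/(2M)$ and $|X-Y|_\infty\le2\Delta$. It can therefore only belong to the $j$th family. Hence $\mu_i(S_1)+\mu_i(S_2)\le\mu_i(S)$ for at least $\ell-1$ of the indices $i$. H\"older's inequality in these factors, and monotonicity in the remaining one, complete the induction. Finally take $S=E_0$.
\end{proof}

Fix $\psi\in C_c^\infty((-1,1)^n)$ with $\sum_{a\in\Z^n}\psi(\xi-a)=1$, and fix $N=N_0+10n$. For $s\ge1$ put
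\[
f_{s,a}=\psi(sD-a)f,\qquad\Phi_s(x)=s^{-n}\langle x/s\rangle^{-N}.
\]
The next lemma describes how the mass of $f_{s,a}$ is transported.

\begin{lemma}\label{caps}
Uniformly in $s\ge1$,
\begin{equation}\label{bessel}
\sum_a|f_{s,a}|^2\lesssim\Phi_s*|f|^2,\qquad\sum_a|G(f_{s,a})|^2\lesssim\Phi_s*\bigl(|Gf|^2+(s/R)^2|f|^2\bigr).
\end{equation}
Moreover, if $h=f_{s,a}$ and $\rho=\Phi_s*|h|^2$, then $\partial_t\rho+\dv_x(\rho W)=e$, where $W$ is Lipschitz in $x$ and
\begin{equation}\label{current}
|W+\nabla_\xi\kappa(t,x,a/s)|\lesssim1/s,\qquad\|e(t)\|_1\lesssim\|h\,Gh(t)\|_1+(s/R)\|h(t)\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $x$, the numbers $f_{s,a}(x)$ are, up to normalization, the Fourier coefficients of the $2\pi s$-periodization of $y\mapsto\check\psi(y/s)f(x-y)$. Parseval's identity and the Cauchy--Schwarz inequality give the first bound in \eqref{bessel}, with any exponent in place of $N$.

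We now suppress $t$. By \eqref{kappa},
\begin{equation}\label{freeze}
\bigl|\bigl(\kappa(y,D)-\kappa(x_0,D)\bigr)f(y)\bigr|\lesssim R^{-1}|y-x_0|\,(\Phi_1*|f|)(y).
\end{equation}
Since $\kappa(x_0,D)$ commutes with $\psi(sD-a)$, the value of $G(f_{s,a})-(Gf)_{s,a}$ at $x_0$ is that of $\psi(sD-a)$ applied to the function inside the modulus in \eqref{freeze}. So the second bound in \eqref{bessel} follows from the first.

Next, $\partial_t\rho(x)=-2\int\Phi_s(x-y)\im\bigl(\bar h\,(\kappa(y,D)h+Gh)\bigr)(y)\,dy$. The term containing $Gh$ is put into $e$. By \eqref{freeze}, so is the error made in replacing $\kappa(y,D)$ by $\kappa(x,D)$. On the Fourier support of $h$ write
\[
\kappa(x,\xi)=\kappa(x,a/s)-V(x)\cdot(\xi-a/s)+r_x(\xi),\qquad V(x)=-\nabla_\xi\kappa(x,a/s).
\]
Here $r_x$ is real and is cut off to $|\xi-a/s|\lesssim1/s$. Its kernel satisfies $|\check r_x(y)|\lesssim_k s^{-n-2}\langle y/s\rangle^{-k}$ for all $k$, and $\nabla_x\check r_x$ satisfies the same bound with an extra factor $1/R$.

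The affine part of $\kappa$ contributes $-V\cdot\nabla\rho=-\dv(\rho V)+O(\rho/R)$. The function $b_x(y,y')=\im\bigl(\overline{h(y)}\,\check r_x(y-y')h(y')\bigr)$ is antisymmetric in $(y,y')$. Hence $r_x$ contributes
\[
-\iint\bigl(\Phi_s(x-y)-\Phi_s(x-y')\bigr)b_x(y,y')\,dy\,dy'=-\dv j+O(\rho/R),
\]
where
\[
j(x)=\iint(y'-y)\,b_x(y,y')\int_0^1\Phi_s\bigl(x-y'-\tau(y-y')\bigr)\,d\tau\,dy\,dy' .
\]
The kernel bounds give $|j|\lesssim\rho/s$ and $|\nabla j|+|\nabla\rho|\lesssim\rho$. Take $W=V+j/\rho$, or $W=V$ at times when $h=0$.
\end{proof}

Put $\beta_s=s^{-n(1/2-1/p)}$. By Bernstein's inequality,
\begin{equation}\label{bern}
S_s[f](t):=\Bigl(\sum_a\|f_{s,a}(t)\|_p^2\Bigr)^{1/2}\lesssim\beta_s\|f(t)\|_2 .
\end{equation}
The assumption $p>p_d$ means that
\begin{equation}\label{sigma}
s^3\beta_s^p=s^{-\sigma},\qquad\sigma=\tfrac n2(p-p_d)>0 .
\end{equation}
Let $\ell\ge2$ be the least integer with $p>2\ell/(\ell-1)$. Then $\ell\le d$, and $p\le2\ell/(\ell-2)$ if $\ell\ge3$.

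Let $K\ge2$ be a large integer and let $w_0\le w\le R^{1/3}$, where $w_0=w_0(K)$ is sufficiently large. We use the splitting $u=v+z$ at scale $w$, and put $T=(Kw)^2$. Call a time $t_0$ \emph{good} if $\|z(t_0)\|_2\le1$ and $\int_{t_0}^{t_0+T}\cE\le1$. By \eqref{hyp} the other times form a set of measure $O_K(w^3)$.

For $a\in\Z^n$ let $\ch(a)=\{b\in\Z^n:|b/K-a|_\infty\le2\}$. Each $b$ lies in at most $5^n$ of these sets, and
\begin{equation}\label{child}
v_{w,a}=\psi(wD-a)\sum_{b\in\ch(a)}v_{Kw,b}.
\end{equation}
Call $(b_1,\dots,b_\ell)$ \emph{transversal} if its entries lie in a common set $\ch(a)$ and the matrix with columns $b_i-b_1$, $i\ge2$, has least singular value at least $5n$.

A subset of $\ch(a)$ that contains no transversal tuple lies within distance $O(1)$ of an affine subspace of dimension $\ell-2$. To see this, choose $b_1,\dots,b_\ell$ in the set, each as far as possible from the affine hull of its predecessors. In a Gram--Schmidt basis the matrix is then a decreasing diagonal matrix times a unipotent one with entries of modulus at most $1$. So the last of the distances is bounded by a constant times the least singular value.

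Summing over transversal tuples, we define
\[
B(t)^2=\sum_{(b_1,\dots,b_\ell)}\Bigl\|\prod_{i=1}^\ell\bigl(\Phi_w*|v_{Kw,b_i}(t)|^2\bigr)^{1/(2\ell)}\Bigr\|_p^2 .
\]

\begin{lemma}\label{broad}
We have $\int_{\mathrm{good}}B(t)^p\,dt\lesssim_Kw^{-\sigma}$.
\end{lemma}

\begin{proof}
Let $K'=K'(K)$ be large, to be fixed below, and put $s=K'w$ and $\rho_c=\Phi_s*|v_{s,c}|^2$. As in \eqref{child},
\[
\Phi_w*|v_{Kw,b}|^2\lesssim_K\sum_{|Kc/K'-b|_\infty\le2}\rho_c .
\]
Hence $B^2\lesssim_K\sum\|\prod_i\rho_{c_i}^{1/(2\ell)}\|_p^2$, where the sum is over tuples for which the matrix with columns $(c_i-c_1)/K'$ is bounded and has least singular value at least $1/K$. Each $c$ occurs in $O_K(1)$ of these tuples.

Divide $[-2AR,2AR]$ into $O_K(w)$ intervals $I$ with $|I|\le R/s$ and $\int_I\cE\le1$. Consider one that contains a good time $t_I$; then $\|v(t_I)\|_2\lesssim1$. Let $W_c$ and $e_c$ be given by Lemma~\ref{caps}. From \eqref{bessel}, \eqref{current} and the properties of $m$ we get $\sum_c\|e_c(t)\|_1\lesssim_K\cE(t)$.

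Let $X_c(t,y)$ be the flow of $W_c$ on $I$, with $X_c(t_I,y)=y$. On the space-time flow lines, labelled by $y$, define the measure
\[
d\mu_c=\sup_{t\in I}\bigl[\rho_c(t,X_c(t,y))\det\partial_yX_c(t,y)\bigr]\,dy .
\]
By Liouville's formula the expression in brackets has $t$-derivative $e_c\det\partial_yX_c$. Therefore
\begin{equation}\label{mass}
\sum_c\|\mu_c\|\le\sum_c\Bigl(\|\rho_c(t_I)\|_1+\int_I\|e_c\|_1\Bigr)\lesssim_K1 .
\end{equation}
Since $\rho_c(t)$ varies by a bounded factor on balls of radius $w$, we also have
\begin{equation}\label{point}
w^n\rho_c(t,x)\lesssim\mu_c\bigl(\text{flow lines meeting }\{t\}\times B(x,w)\bigr),\qquad t\in I .
\end{equation}

Fix a tuple $(c_i)$ and tile $\R^n$ by cubes $Q$ of side $R/s$. We have $R/s\ge w$ if $w_0\ge K'$. Let $\mu_{i,Q}$ be the restriction of $\mu_{c_i}$ to the lines that come within distance $w$ of $Q$. These lines stay in a bounded dilate of $Q$, so $\sum_Q\|\mu_{i,Q}\|\lesssim\|\mu_{c_i}\|$. Their velocities are $V_i+O(1/s)$, where $V_i=-\nabla_\xi\kappa(t_I,x_Q,c_i/s)$, the point $x_Q$ is the centre of $Q$, and the constant is independent of $K'$.

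In the variables $(t/w^2,(x-V_1t)/w)$ the lines have tangents $(1,w(V_i-V_1))+O(1/K')$. Here
\[
w(V_i-V_1)=-\nabla_\xi^2\kappa(t_I,x_Q,c_1/s)\,\frac{c_i-c_1}{K'}+O(1/w).
\]
By \eqref{kappa}, the vectors $(1,w(V_i-V_1))$ are sent to the first $\ell$ coordinate vectors by a linear map which, together with its inverse, has norm $O(K)$. We fix $K'$ so large that Lemma~\ref{kakeya} applies after this map, with $q=p/(2\ell)$.

A unit cube in the new variables has volume $O_K(w^{n+2})$ in the old ones. Thus \eqref{point} and Lemma~\ref{kakeya} give
\[
\int_{I\times Q}\prod_i\rho_{c_i}^{\,q}\lesssim_Kw^2\beta_w^p\prod_i\|\mu_{i,Q}\|^{q}.
\]
Sum over $Q$ by H\"older's inequality, and then over the tuples by Minkowski's inequality. With \eqref{mass} we obtain
\[
\int_IB^p\,dt\lesssim_Kw^2\beta_w^p\Bigl(\sum_c\|\mu_c\|\Bigr)^{p/2}\lesssim_Kw^2\beta_w^p .
\]
There are $O_K(w)$ intervals, and \eqref{sigma} completes the proof.
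\end{proof}

\begin{lemma}\label{window}
Let $\eps>0$, $t_0\in\R$ and $J=[t_0,t_0+T]$. With $C_\eps$ independent of $K$,
\[
\Bigl(\frac1T\int_JS_w[v]^p\,dt\Bigr)^{1/p}\le C_\eps K^\eps S_{Kw}[v](t_0)+C_KB(t_0)+C_K\beta_w\Bigl(\int_J\cE\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $a$ and put $\xi_a=a/w$ and $f=\sum_{b\in\ch(a)}v_{Kw,b}$. We may assume that $|\xi_a|\le1/5$. By \eqref{child}, $\|v_{w,a}(t)\|_p\lesssim\|f(t)\|_p$. For $y\in K^2w\Z^n$ put
\[
\kappa_y=\kappa(t_0,y,\cdot),\qquad y(t)=y-(t-t_0)\nabla\kappa_y(\xi_a),\qquad F_y(t)=e^{i(t-t_0)\kappa_y(D)}f(t_0).
\]
Since $T/R\le K^2/w$ is small, $y\mapsto y(t)$ extends to a small Lipschitz perturbation of the identity for $t\in J$. So the points $y(t)$ are $w$-separated, and the tubes $Q_y=\{t\in J,\ |x-y(t)|\le2\sqrt n\,K^2w\}$ cover $J\times\R^n$.

We first compare $f$ with $F_y$. Let $\vartheta(t)=\int_{t_0}^t\bigl(\kappa(t',y(t'),\xi_a)-\kappa_y(\xi_a)\bigr)dt'$. For $|\xi-\xi_a|\lesssim1/w$ we have
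\[
|\kappa(t,x,\xi)-\kappa_y(\xi)-\vartheta'(t)|\lesssim\frac{|x-y(t)|}R+\frac T{Rw}\lesssim_K\frac wR\Bigl\langle\frac{x-y(t)}w\Bigr\rangle,
\]
and the same bound holds after applying powers of $w^{-1}\partial_\xi$. For $|\tau|\le T$, the operator $e^{i\tau\kappa_y(D)}$, smoothly cut off to these frequencies, has kernel $O_{K,k}\bigl(w^{-n}\langle(x+\tau\nabla\kappa_y(\xi_a))/w\rangle^{-k}\bigr)$ for every $k$. Duhamel's formula and the Cauchy--Schwarz inequality therefore give, on $Q_y$,
\[
|e^{-i\vartheta}f-F_y|^2\lesssim_KE_{a,y}:=T\int_J\Bigl(\Phi_w*\bigl(|Gf|^2+(w/R)^2|f|^2\bigr)\Bigr)(t,y(t))\,dt .
\]
We have $T\lesssim_Km^{-1}$ and, because $w^3\le R$, also $T(w/R)^2\lesssim_Km$. So \eqref{bessel} and the separation of the points $y(t)$ yield $\sum_{a,y}E_{a,y}\lesssim_Kw^{-n}\int_J\cE$. At each $t\in J$ the errors thus contribute at most
\[
C_Kw^{n/p}\Bigl(\sum_{a,y}E_{a,y}\Bigr)^{1/2}\lesssim_K\beta_w\Bigl(\int_J\cE\Bigr)^{1/2}
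\]
to $S_w[v](t)$.

It remains to bound $F_y$ on $Q_y$. Write $f_b=v_{Kw,b}(t_0)$ and $F_y=\sum_bF_b$ accordingly. Use the variables $\tau=(t-t_0)/w^2$ and $\tilde x=(x-y(t))/w$, and remove a unimodular factor common to all $b$. Then $Q_y$ has size $K^2$ in every direction. The function $F_b$ has frequencies $\eta$ within $O(1/K)$ of $b/K-a$, and it evolves with a symbol
\[
\tfrac12\nabla^2\kappa_y(\xi_a)\eta\cdot\eta+O(1/w)=\tfrac12\nabla^2\kappa_y(\xi_a)\eta\cdot\eta+O(K^{-2})
\]
whose derivatives are bounded.

Let $\chi$ be a Schwartz function of $(\tau,\tilde x)/K^2$, with space-time Fourier support in the ball of radius $K^{-2}$ and $|\chi|\ge1$ on $Q_y$. At time $\tau$ the propagator of $F_b$ has a kernel whose integral against $\langle\tilde x/K^2\rangle^{n+1}$ is $O(\langle\tau/K^2\rangle^C)$. Measuring norms in the original variables, and with $\omega_y=\langle(x-y)/(K^2w)\rangle^{-n-1}$, we get
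\begin{equation}\label{two}
\|\chi F_b\|_{L^p(\R^d)}\lesssim T^{1/p}\|\omega_yf_b\|_p,\qquad
\|F_b\|_{L^p(Q_y)}\lesssim_K(Tw^n)^{1/p}\bigl(\Phi_w*|f_b|^2\bigr)^{1/2}(y).
\end{equation}
The second bound comes from the pointwise kernel estimate used above.

Call $b$ significant if $\|F_b\|_{L^p(Q_y)}\ge K^{-n}\max_{b'}\|F_{b'}\|_{L^p(Q_y)}$. The other indices together contribute at most a constant times this maximum. If the significant indices contain a transversal tuple, then
\[
\|F_y\|_{L^p(Q_y)}\lesssim_K\prod_i\|F_{b_i}\|_{L^p(Q_y)}^{1/\ell}.
\]

If they do not, their frequencies lie within $O(1/K)$ of an affine subspace of dimension $\ell-2$. After a bounded linear change of $(\tau,\tilde x)$ and a modulation, we may assume that the symbol is $-|\eta|^2+O(K^{-2})$ and that the subspace is $\R^{\ell-2}\times\{0\}$. Freeze the remaining spatial variables and apply Theorem~\ref{dec}, with $k=\ell-2$, to the functions $\chi F_b$, after splitting them into $O(1)$ separated families. Then integrate in the frozen variables, using Minkowski's inequality. For $\ell=2$ there are only $O(1)$ significant indices and nothing needs to be done. In this case we obtain
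\[
\|F_y\|_{L^p(Q_y)}\le C_\eps K^\eps\Bigl(\sum_b\|\chi F_b\|_p^2\Bigr)^{1/2}.
\]

Now insert \eqref{two} and sum over $y$. Since $\sum_y\omega_y^p\lesssim1$, and since $\Phi_w*|f_b|^2$ varies by a factor $O_K(1)$ on cubes of side $K^2w$,
\[
\Bigl(\frac1T\sum_y\|F_y\|_{L^p(Q_y)}^p\Bigr)^{1/p}\le C_\eps K^\eps\Bigl(\sum_{b\in\ch(a)}\|f_b\|_p^2\Bigr)^{1/2}+C_K\sum\Bigl\|\prod_i\bigl(\Phi_w*|f_{b_i}|^2\bigr)^{1/(2\ell)}\Bigr\|_p .
\]
The last sum is over the transversal tuples in $\ch(a)$. Take the $\ell^2$ norm in $a$ and apply Minkowski's inequality in $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{evol}]
Put $\cN(w)=\|S_w[u]\|_{L^p(dt)}$. Then $\cN(w)^p=\int T^{-1}\int_JS_w[u]^p\,dt\,dt_0$. By \eqref{bern}, the times $t_0$ that are not good contribute $O_K(w^3\beta_w^p)$.

If $t_0$ is good, \eqref{energy} shows that $\|v(t)\|_2$, and hence $\|z(t)\|_2$, is $O(1)$ on $J$. Lemma~\ref{window} and \eqref{bern} then bound $(T^{-1}\int_JS_w[u]^p)^{1/p}$ by
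\[
C_\eps K^\eps S_{Kw}[u](t_0)+C_KB(t_0)+C_K\beta_w\Bigl(\int_J\cE+\|z(t_0)\|_2^2+\frac1T\int_J\|z(t)\|_2^2\,dt\Bigr)^{1/p}.
\]
By \eqref{hyp}, the expression in parentheses has integral $O_K(w^3)$ in $t_0$. With Lemma~\ref{broad} and \eqref{sigma} we arrive at
\[
\cN(w)\le C_\eps K^\eps\cN(Kw)+C_Kw^{-\sigma/p},\qquad w_0\le w\le R^{1/3}.
\]
For $w>R^{1/3}$, \eqref{bern} gives $\cN(w)^p\lesssim R\beta_w^p\le w^{-\sigma}$. Take $\eps=\sigma/(2p)$ and fix $K$ so that $C_\eps K^{\eps-\sigma/p}\le1/2$. Iteration gives $\cN(w_0)\lesssim1$, and so $\|u\|_p\lesssim w_0^{n/2}\cN(w_0)\lesssim1$.
\end{proof}

\section{Bounds on spectral clusters}\label{s4}

We now pass from the first order equation back to $P$.

\begin{proposition}\label{local}
Let $\Omega$ be convex, assume \eqref{set1} and \eqref{set2}, and let $p_d<p<\infty$. Then $u=u'+u''$ on $\Omega$, with $\|u'\|_p+\|u''\|_2\lesssim1$.
\end{proposition}

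\begin{proof}
We may assume that $R$ is large. Multiplication by a smooth cutoff at scale $R$ preserves \eqref{set2} up to a constant. So we may also assume that $u$ is supported in a ball $B$ whose radius is a small multiple of $R$. Extend $g$ from $\overline{\Omega\cap B}$ to $\R^d$ by composing it with the nearest point projection. After a linear change of variables, which only changes $A$, we have $|g-I|\le1/100$ everywhere.

Write $1=\pi_\infty+\sum_j\pi_j$, where the finitely many $\pi_j$ are smooth and supported in balls of radius $1/8$ centred on the unit sphere, and $\pi_\infty(\zeta)=0$ for $||\zeta|-1|\le1/16$. We use the same letters for the corresponding Fourier multipliers on $\R^d$.

Split $u=v+z$ by Lemma~\ref{layer} with $w=1$. The commutator $[g,\pi_\infty]$ has norm $O(1/R)$ on $L^2$, so
\[
\|P\pi_\infty v\|_{H^{-1}}\lesssim\|Pv\|_2+R^{-1}\|\nabla v\|_2\lesssim1 .
\]
On the support of $\pi_\infty$ we have $||\zeta|^2-1|\ge(1+|\zeta|^2)/20$. As $|g-I|\le1/100$, it follows that $\|\pi_\infty v\|_{H^1}\lesssim1$. Hence $u''=\pi_\infty u$ satisfies $\|u''\|_2\lesssim1$.

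Let $\pi$ be one of the $\pi_j$, and rotate so that its ball is centred on the positive $t$-axis. For $X=(t,x)$ and $\zeta=(\tau,\xi)$, let $\kappa(X,\xi)$ be the positive root $\tau$ of $g(X)\zeta\cdot\zeta=1$, cut off smoothly outside $|\xi|\le1/4$. Then \eqref{kappa} holds. Near the support of $\pi$,
\[
\tau-\kappa(X,\xi)=b(X,\zeta)\bigl(g(X)\zeta\cdot\zeta-1\bigr),
\]
where $b$ is smooth in $\zeta$, uniformly in $X$. Thus $G\pi v(X_0)$ is the value at $X_0$ of the multiplier $b(X_0,\cdot)\pi$ applied to $Pv+\dv\bigl((g-g(X_0))\nabla v\bigr)$. Therefore, for every $k$ and with convolution in $\R^d$,
\[
|G\pi v|\lesssim_k\langle\cdot\rangle^{-k}*\bigl(|Pv|+R^{-1}|\nabla v|\bigr).
\]

Let $\eta(t)$ be a cutoff at scale $R$ that equals $1$ for $|t|\le AR$ and $0$ for $|t|\ge2AR$. For each $w$, Lemma~\ref{layer} and the last bound show that the splitting $\eta\pi u=\eta\pi v+\eta\pi z$ satisfies \eqref{hyp}. Here we use that $m\ge w/R$ and that $m(X)\lesssim\langle(X-Y)/w\rangle^{N_0}m(Y)$.

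Taking $w=1$, we get $\sup_t\|\eta\pi v(t)\|_2\lesssim1$ from \eqref{energy}. We also get $\sup_t\|\pi z(t)\|_2\lesssim\|z\|_2\lesssim1$ from Bernstein's inequality in $t$. So Proposition~\ref{evol} gives $\|\pi u\|_{L^p(\Omega)}\lesssim1$, and we take $u'=\sum_j\pi_ju$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{closed}]
Let $p_d<p<\infty$, and let $u=\Pi_\lambda u$ with $\|u\|_2\le1$. Then $\|(L-\lambda^2)u\|_2\le3\lambda$. In the setting of Theorem~\ref{main}, place the origin at the centre of a largest inscribed ball. The function $\lambda^{-(d-1)/2}u(\cdot/\lambda)$ then satisfies \eqref{set2} with $R=\lambda$, up to a constant. Proposition~\ref{local} gives
\begin{equation}\label{split}
u=u'+u'',\qquad\|u'\|_p\lesssim\lambda^{\gamma(p)},\qquad\|u''\|_2\lesssim\lambda^{-1/2}.
\end{equation}
On a closed manifold, first multiply $u$ by a partition of unity subordinate to coordinate balls. In coordinates $L$ equals $-\dv(g\nabla)$ plus a first order operator with bounded coefficients, which contributes $O(\lambda)$ in $L^2$. So \eqref{split} holds there as well.

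The Nash inequality gives the standard bound~\cite[Chapter~2]{Da}
\begin{equation}\label{heat}
\|e^{-L/\lambda^2}\|_{p_1\to p_2}\lesssim\lambda^{d/p_1-d/p_2},\qquad1\le p_1\le p_2\le\infty .
\end{equation}
Apply \eqref{split} to the cluster $e^{L/\lambda^2}u$, which has norm at most $e^4$, and then use \eqref{heat}. This yields $\|u\|_p\lesssim\lambda^{\gamma(p)}$ and $\|u\|_\infty\lesssim\lambda^{(d-1)/2}$. For $2\le p\le p_d$, interpolate between $L^2$ and an exponent slightly above $p_d$. This proves \eqref{bounds}.

We turn to the optimality of the exponent. Let $g=I$ and
\[
\Omega=\{(x,y)\in\R^2\times\R^{d-2}:|x|+|y|<1\}.
\]
By Weyl's law there are arbitrarily large $\lambda$ for which $\Pi_\lambda$ has rank $\gtrsim\lambda^{d-1}$. For these, $\|\Pi_\lambda\|_{2\to\infty}\gtrsim\lambda^{(d-1)/2}$. By \eqref{heat}, $\|\Pi_\lambda\|_{2\to\infty}\lesssim\lambda^{d/p}\|\Pi_\lambda\|_{2\to p}$. Hence $\gamma(p)$ is optimal for $p\ge p_d$.

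Finally let $u$ be the normalized lowest eigenfunction with angular momentum $k$ in the $x$-plane, and let $\lambda^2\ge k^2$ be its eigenvalue. Take a trial function which, in the variables $(|x|,y)$, is a bump of width comparable to $k^{-2/3}$ at a comparable distance from $(1,0)$. It shows that $\lambda^2\le k^2+Ck^{4/3}$. Since $\lambda^2\ge k^2\int|x|^{-2}|u|^2$, we get
\[
\int_\Omega(1-|x|)\,|u|^2\le Ck^{-2/3}.
\]
So half of the mass of $u$ lies in $\Omega\cap\{1-|x|\le2Ck^{-2/3}\}$, a set of volume $O(k^{-2(d-1)/3})$. H\"older's inequality gives $\|u\|_p\gtrsim\lambda^{\frac{2(d-1)}3(\frac12-\frac1p)}$, which is the required lower bound for $p\le p_d$.
\end{proof}

\end{document}
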